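\documentclass[11pt, reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumerate,amsthm}
\usepackage[colorlinks, breaklinks]{hyperref}
\hypersetup{linkcolor=black,citecolor=blue,urlcolor=black}

\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mfa}{\mathfrak{a}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qst}[thm]{Question}

\title{The Regularity of Quadratic Ideals of Every Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stillman's Question has an equivalent form, which asks how large the regularity of a graded ideal can be, given only the number and degrees of its generators. For $n$ quadrics, the known examples are doubly exponential in $n$ and the known bounds are triply exponential. We determine the rate of growth in every height. In height $2$, the largest regularity is exactly $\max\{n,3\}$. In height $3$, it is doubly exponential in $n$. In height $h$, with $3\le h<n$, its double logarithm is $2^{\Theta(h)}(n-h)$. In particular, the regularity of $n$ quadrics can be triply exponential in $n$, even for an almost complete intersection.
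\end{abstract}
\maketitle

\section{Introduction}

Stillman asked for a bound on the projective dimension of a graded ideal that depends only on the number and degrees of its generators \cite{PS09}. Caviglia showed that this is equivalent to the same request for Castelnuovo--Mumford regularity; see \cite{MS13}. Ananyan and Hochster \cite{AH1} proved that such bounds exist, other proofs were given in \cite{ESS,DLL}, and explicit bounds in all degrees appear in \cite{CLM25}. We are concerned with the size of the optimal bound for quadrics.

\begin{qst}\label{question}
How large can the regularity of an ideal of height $h$ generated by $n$ quadrics be, if the number of variables is unrestricted?
\end{qst}

Fix an infinite field $\kk$. Write $R(h,n)$ and $P(h,n)$ for the largest values of $\reg I$ and $\pd(S/I)$, where $S$ runs over the polynomial rings over $\kk$ and $I$ runs over the ideals of height $h$ generated by at most $n$ quadrics. All logarithms are to base $2$.

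Upper bounds on $P$ give upper bounds on $R$, because $\log\log R(h,n)\le P(h,n)$ by a theorem of Caviglia and Sbarra \cite{CS05}. Ananyan and Hochster \cite[Theorem 1.11]{AH2} proved that $P(h,n)\le 2^{n+1}(n-2)+4$, which makes the regularity at most triply exponential in $n$. They also conjectured that $P(h,n)\le h(n-h+1)$ \cite[Conjecture 11.4]{AH2}, which would leave no room for triply exponential growth. Huneke, Mantero, McCullough and Seceleanu \cite{HMMS1} proved this conjecture in height $2$. Recently, Greif, Mantero and McCullough \cite{GMM} obtained the linear bound $P(3,n)\le\max\{3n+1,4n-10\}$.

In the other direction, Koh \cite{Koh98} adapted the ideals of Mayr and Meyer \cite{MM82} to produce $n$ quadrics whose regularity is doubly exponential in $n$. This leaves a gap of a full exponential, and it does not say what happens in a fixed height. Table~\ref{table1} compares the bounds that follow from these papers with the results below.

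\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Height & Earlier bounds on $\log\log R$ & Reference & This paper\\
\hline
$2$ & $O(n)$ & \cite{HMMS1} & $R=\max\{n,3\}$\\
\hline
$3$ & $O(n)$ & \cite{GMM} & $\log\log R=\Theta(n)$\\
\hline
$3\le h<n$ & $2^{O(n)}$ & \cite{AH2} & $\log\log R=2^{\Theta(h)}(n-h)$\\
\hline
arbitrary & between $\Omega(n)$ and $2^{O(n)}$ & \cite{Koh98,AH2} & $\log\log R=2^{\Theta(n)}$\\
\hline
\end{tabular}
\medskip
\caption{The largest regularity $R$ of an ideal generated by $n$ quadrics}\label{table1}
\end{table}

This paper answers Question~\ref{question}, exactly for $h\le 2$ and up to the constant in the exponent of $h$ for $h\ge3$. In Theorem~\ref{mainthm} we prove that $R(2,n)=\max\{n,3\}$, and that there is an absolute constant $c>0$ such that
\[
c\,2^{h/33}(n-h)-1\;\le\;\log\log R(h,n)\;\le\;P(h,n)\;\le\;2^{h+3}h^2(n-h+1)
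\]
whenever $3\le h<n$. Thus the regularity jumps from linear to doubly exponential between heights $2$ and $3$, and it becomes triply exponential when the height grows with $n$. The two outer terms also show that the projective dimension is linear in $n$ in each fixed height, with a slope that is exponential in $h$ rather than equal to $h$.

The lower bounds come from a simulation result, Theorem~\ref{universal}. Suppose a graded ideal $J$ can be written down using $\sigma$ occurrences of variables. Then its quotient ring is a direct summand of a ring defined by $O(\sigma)$ quadrics of height at most $3$, and the regularity of $J$ is retained up to an additive constant that depends on its generating degree. Each time the height is allowed to rise by $16$, the number of quadrics needed is halved, at the cost of $16$ new ones. Hence $O(\log\sigma)$ quadrics are enough to simulate $J$.

Several ingredients have a history. Bounding regularity from below through a direct summand over a smaller polynomial ring is the method of McCullough \cite[Proposition 2.1]{Mc2}, who builds on \cite{CCMPV,Choe}. That a pair of linear operators can encode arbitrary problems of linear algebra is classical; see for instance \cite{GP69}. The general upper bound uses the subalgebra method of \cite{AH0,AH2}. Other sources are indicated where they are used.

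Section~\ref{SecBack} fixes notation and records the results we quote. Section~\ref{SecUpper} treats height $2$ and proves the upper bound in every height. Section~\ref{SecLower} contains the simulation theorem, and Section~\ref{SecMain} assembles the main result.

\section{Background}\label{SecBack}

All polynomial rings are standard graded over the infinite field $\kk$, and all modules are finitely generated and graded. The regularity of a module $M$ is $\reg M=\max\{j-i\mid\beta_{ij}(M)\ne0\}$, so that $\reg I=\reg(S/I)+1$ for a nonzero proper ideal $I$. We use the following standard facts without comment.
\begin{itemize}
\item Regularity is unchanged by extending the field or adjoining variables. If a linear form $v$ kills $M$, then $M$ has the same regularity over $S$ and over $S/(v)$.
\item If $0\to M'\to M\to M''\to0$ is exact, then $\reg M\le\max\{\reg M',\reg M''\}$.
\item A nonzero socle element of degree $d$ gives $\reg M\ge d$. If $M$ has finite length, then $\reg M$ is its top degree.
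\item Adding the square of a new variable to an ideal raises both its height and its regularity by $1$.
\end{itemize}
A module is called \emph{linear} if it is generated in degree $0$ and presented by a matrix of linear forms. Nothing is assumed about its higher syzygies.

\begin{thm}[{\cite[Corollary 2.6]{CS05}}]\label{CS}
An ideal generated by forms of degree at most $d$ in $p\ge2$ variables has regularity at most $(2d)^{2^{p-2}}$.
\end{thm}

\noindent Factoring out a maximal regular sequence of linear forms on $S/I$ preserves the Betti numbers and leaves $\pd(S/I)$ variables. Therefore every nonzero ideal $I$ generated by quadrics satisfies
\begin{equation}\label{regpd}
\log\log\reg I\le\pd(S/I).
\end{equation}

\begin{prop}[{\cite[Lemma 3.3]{AH0}}]\label{subalg}
If the generators of $I$ lie in the $\kk$-algebra generated by a homogeneous regular sequence of length $p$, then $\pd(S/I)\le p$.
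\end{prop}

The only ideals of large regularity that we quote are the following.

\begin{thm}[{\cite{MM82,BS88}; see also \cite[Example 3.9]{BM93}}]\label{MM}
There is a constant $C$ such that, over any field and for each $r\ge1$, there is a graded ideal $J_r$ with $\reg J_r\ge2^{2^r}$ that is generated by at most $Cr$ monomials and binomials of degree at most $C$.
\end{thm}

The next statement is read off from the Buchsbaum--Rim complex, whose $i$th term, for $i\ge2$, is generated in degree $b+i-1$.

\begin{prop}[{cf. \cite[Section A2.6]{Eis95}}]\label{BR}
Let $M$ be a linear module presented by a $b\times\rho$ matrix, where $\rho\ge b$, and suppose the maximal minors generate an ideal of height $\rho-b+1$. Then $\reg M\le b-1$, with equality if $\rho>b$.
\end{prop}

\begin{cor}\label{finitelength}
A linear module of finite length with $b$ generators vanishes in all degrees $\ge b$.
\end{cor}

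\begin{proof}
Let $N$ be the number of variables. The presentation matrix has rank $b$ at each point of $\mathbb P^{N-1}$. Since $b\times(N+b-1)$ matrices drop rank in codimension $N$, a dimension count shows that $N+b-1$ general combinations of the columns have the same property. The module is a quotient of their cokernel, to which Proposition~\ref{BR} applies.
\end{proof}

Linear modules with two generators are classified by the Kronecker--Weierstrass normal form of a matrix pencil.

\begin{thm}[{cf. \cite[Chapter XII]{Gan59}}]\label{KW}
Suppose $\kk$ is algebraically closed. Let $M$ be a linear module with two generators, presented by a matrix whose columns are linearly independent over $\kk$ and whose entries span $S_1$. One can choose the generators $e_0,e_1$, the variables and the relations so that the relations split into blocks in disjoint sets of variables. A block of length $m$ has one of the following forms, with $0\le i<m$ in each case.
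\begin{enumerate}[(i)]
\item A scroll block: $v_ie_1=v_{i+1}e_0$, in variables $v_0,\dots,v_m$.
\item A Jordan block of eigenvalue $\lambda$: $v_i(e_1-\lambda e_0)=v_{i+1}e_0$, in variables $v_0,\dots,v_{m-1}$, where $v_m=0$.
\item A nilpotent block: $v_ie_1=v_{i+1}e_0$, in variables $v_1,\dots,v_{m-1}$, where $v_0=v_m=0$.
\end{enumerate}
Replacing $e_1$ by $e_1-\lambda e_0$ subtracts $\lambda$ from each eigenvalue and preserves the types and lengths of the blocks.
\end{thm}

Finally, we need to compare a module with its pieces under a second grading. Let $T$ and $Z$ be sets of variables. A \emph{weight grading} on $\kk[T,Z]$ gives each variable in $T$ weight $0$ and each variable in $Z$ a positive integer weight. If $M$ is graded by both degree and weight, then its part $M^{[a]}$ of weight $a$ is a graded $\kk[T]$-module, and it is a direct summand of $M$ over $\kk[T]$.

\begin{lem}\label{weights}
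If $M$ is generated by elements of nonnegative weight, then
\[
\reg_{\kk[T]}M^{[a]}\le\reg M+a .
\]
\end{lem}

\begin{proof}
Let $\mathbf F_\bullet$ be the minimal bigraded free resolution of $M$. Its basis elements have nonnegative weight, and $\mathbf F_\bullet^{[a]}$ is a free resolution of $M^{[a]}$ over $\kk[T]$. A basis of $F_i^{[a]}$ consists of products of a basis element of $F_i$ with a monomial in $Z$ of weight at most $a$. Such a product has degree at most $\reg M+i+a$.
\end{proof}

\section{Upper Bounds Based on Height}\label{SecUpper}

In this section $\kk$ is algebraically closed. We begin with height $2$, where everything depends on linear modules with two generators. The normal form in Theorem~\ref{KW} was used by Nguyen, Thieu and Vu \cite{NTV15} to study the $2\times2$ minors of the same matrices. There, too, the difficulty comes from the nilpotent blocks.

\begin{lem}\label{twogens}
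If $M$ is a linear module with two generators and at most $\rho$ relations, then $\reg M\le\max\{1,\rho-3\}$.
\end{lem}

\begin{proof}
Discard redundant relations and unused variables, and put the presentation in the form of Theorem~\ref{KW}. We may take $\rho$ to be the number of remaining relations.

\medskip\noindent\textbf{Case 1: there are no nilpotent blocks.} We show by induction on $\rho$ that $\reg M\le1$. This is clear for $\rho\le1$. If $\rho\ge2$ and all blocks are scroll blocks, then the $2\times2$ minors define a rational normal scroll of codimension $\rho-1$, and Proposition~\ref{BR} applies.

Otherwise we may assume that $0$ is an eigenvalue. Choose a shortest Jordan block of eigenvalue $0$. Let $m$ be its length and let $v=v_{m-1}$ be its last variable. Since $ve_1=0$, the submodule $vM$ is generated by $ve_0$.

Call a block \emph{active} if it is a scroll block or a Jordan block of eigenvalue $0$, and let $T_0$ be the set of initial variables $v_0$ of the active blocks. Every variable $w\notin T_0$ satisfies $we_0\in Se_1$. For active blocks this is immediate, and for the other blocks it follows by descending induction on the index of $w$. Hence $w$ kills $ve_0$, and $vM=\kk[T_0]\,ve_0$.

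Let $S$ act on $A=\kk[T_0,\tau]/(\tau^m)$ by sending $v_i$ to $\tau^iv_0$ in each active block and all other variables to $0$. Every Jordan block of eigenvalue $0$ has length at least $m$, so $e_0\mapsto1$ and $e_1\mapsto\tau$ define an $S$-linear map $M\to A$. It sends $ve_0$ to $\tau^{m-1}v_0$, which is not killed by any nonzero element of $\kk[T_0]$. Thus $vM\cong\kk[T_0](-1)$, and $\reg vM=1$. The module $M/vM$ over $S/(v)$ is obtained by shortening the chosen block, so $\reg M/vM\le1$ by induction. Therefore $\reg M\le1$.

\medskip\noindent\textbf{Case 2: there is a nilpotent block.} Consider such a block, with variables $z_1,\dots,z_{m-1}$ and $z_0=z_m=0$. Put $w_i=z_ie_0$, so that $w_1=w_m=0$ and $z_ie_1=w_{i+1}$. Then $(z_1,\dots,z_{m-1})M$ is generated by the $m-2$ elements $w_2,\dots,w_{m-1}$ of degree $1$.

Each relation of $M$ has the form $te_1=t'e_0$ for linear forms $t,t'$. Multiplying it by $z_i$ gives
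\begin{equation}\label{shift}
t\,w_{i+1}=t'w_i\qquad(1\le i\le m-1).
\end{equation}
At any nonzero point of affine space, some relation has $(t,t')\ne(0,0)$, and then the equations \eqref{shift} force every $w_i$ to vanish. So these equations present a module of finite length. By Corollary~\ref{finitelength}, $(z_1,\dots,z_{m-1})M$ vanishes in degrees $\ge m-1$.

Suppose there are at least two blocks, and let $Z$ be the set of variables of all nilpotent blocks. Every block has length $m\le\rho-1$, so $(Z)M$ has finite length and regularity at most $\rho-3$. The quotient $M/(Z)M$ falls under Case 1, and the lemma follows.

If the nilpotent block is the only block, then its matrix has rank $2$ at each nonzero point. So $M$ has finite length, and $\reg M\le1$ by Corollary~\ref{finitelength}.
\end{proof}

\begin{prop}\label{height2}
If $I$ has height $2$ and is generated by at most $n$ quadrics, then $\reg I\le\max\{n,3\}$. For each $n\ge2$, equality holds for some $I$ defined over the prime field.
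\end{prop}

\begin{proof}
As in \cite{HMMS1}, we distinguish cases according to a minimal prime $\mfp$ of $I$ of height $2$.

Suppose $\mfp$ contains no linear form. Since $\mfp$ contains a regular sequence of two quadrics, its multiplicity is $3$ or $4$. If it is $4$, then $\mfp=I$ is a complete intersection. If it is $3$, then $\mfp$ is generated by the three maximal minors of a $2\times3$ matrix of linear forms \cite{EH87}, and $I$ is either $\mfp$ or a complete intersection. In all of these cases $\reg I\le3$.

Otherwise $\mfp=(x,g)$ with $x$ linear. We have $\deg g\le2$, since $I\not\subseteq(x)$. If $\deg g=2$, then $I=x\mfa+(q)$, where $\mfa$ is generated by linear forms and $\mfp=(x,q)$. Here $I:x=\mfa+(q)$, and the exact sequence
\[
0\to S/(\mfa+(q))(-1)\to S/I\to S/(x,q)\to0
\]
gives $\reg I\le3$.

It remains to treat $\mfp=(x,y)$ with $y$ linear. Then $\mfp/I\cong M(-1)$, where $M$ is a linear module with two generators. Its relations are the generators of $I$ and the Koszul relation. By Lemma~\ref{twogens}, $\reg(S/I)\le\reg M+1\le\max\{2,n-1\}$.

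A complete intersection gives equality for $n=2$. For $n\ge3$, let
\[
I=(xa_{i+1}-ya_i\mid0\le i<n)\subseteq S=\kk[x,y,a_1,\dots,a_{n-1}],\qquad a_0=a_n=0.
\]
This ideal lies in $(x,y)$ and contains $xa_1$ and $ya_{n-1}$, so it has height $2$. Grade $S/I$ by the degree in $x,y$ and the degree in the $a_i$. The part of bidegree $(*,1)$ is a finite length $\kk[x,y]$-module presented by an $(n-1)\times n$ matrix. By Proposition~\ref{BR}, it has a nonzero element $\omega$ of bidegree $(n-2,1)$ killed by $x$ and $y$. The part of bidegree $(1,*)$ is presented by a single nilpotent block, so it vanishes in bidegree $(1,2)$ by Corollary~\ref{finitelength}. Hence the $a_i$ kill $\omega$ as well. Thus $\omega$ is a socle element of degree $n-1$, and $\reg I\ge n$.
\end{proof}

We turn to arbitrary height. Let $S$ have $N$ variables. For a quadric $q$, let
\[
b_q(\xi,\eta)=q(\xi+\eta)-q(\xi)-q(\eta)
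\]
be its polar form on $\kk^N$. We use two elementary facts.
\begin{enumerate}[(a)]
\item If $b_q$ vanishes on a subspace $K$, then $q|_K$ is the square of a linear form, which is zero unless the characteristic is $2$. In particular, $q$ is a polynomial in at most $\operatorname{rank}b_q+1$ linear forms.
\item Let $W$ be a space of quadrics, and let $\xi$ lie on a component of $V(W)$ of codimension $h$. Then the linear map $q\mapsto b_q(\xi,-)$ on $W$ has rank at most $h$. Indeed, its image cuts out the Zariski tangent space at $\xi$.
\end{enumerate}
The next lemma takes the place of a classification of the minimal primes.

\begin{lem}\label{decomp}
Let $W$ be a space of quadrics that generates an ideal of height $h$. There is a space $U$ of linear forms with $\dim U\le3h$ such that $W\cap(U)$ has codimension at most $h$ in $W$.
\end{lem}

\begin{proof}
Put $n=\dim W$, and let $X\subseteq\kk^N$ be a component of $V(W)$ of dimension $N-h$. By (b), the set
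\[
\{(q,\xi)\in W\times X\mid b_q(\xi,-)=0\}
\]
has an irreducible component $Y$ of dimension at least $(N-h)+(n-h)$. Let $Y'\subseteq W$ be the closure of the image of $Y$, and let $e$ be its codimension. The fiber of $Y$ over a general $q\in Y'$ has dimension at least $N-2h+e$. This fiber lies in $X$, so $e\le h$. It also lies in the radical $K$ of $b_q$, so the rank $r$ of $b_q$ is at most $2h$.

As $q$ is general, all $(r+1)$-minors of the polar form vanish on $Y'$. Choose coordinates in which $b_q$ consists of one invertible $r\times r$ block and zeros elsewhere. Differentiating the minors that border this block shows that $b_{q'}$ vanishes on $K$ for every $q'$ in the tangent space $W'=T_qY'$. This tangent space has codimension at most $h$ in $W$.

By (a), the restrictions to $K$ of the quadrics in $W'$ are squares of linear forms. These linear forms vanish on $X\cap K$, which has codimension at most $h$ in $K$. So they span a space of dimension at most $h$. Let $U$ be spanned by lifts of a basis of that space and by the $r$ linear forms that define $K$. Then $W'\subseteq(U)$.
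\end{proof}

The following is a form of the argument of Ananyan and Hochster \cite{AH0,AH2}. We include the proof in order to track the dependence on $u$.

\begin{lem}\label{doubling}
Any $u$ linear forms and $m$ quadrics lie in a $\kk$-algebra generated by a homogeneous regular sequence of length at most $2^m(u+2m)$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Let $U$ be the span of the linear forms. If the quadrics form a regular sequence modulo $(U)$, then they and a basis of $U$ form the required sequence.

Otherwise, work modulo $(U)$, where there are, say, $N$ variables. The quadrics vanish on a variety $X$ of codimension at most $m-1$ that is a component of their zero set. By (b), each point of $X$ lies in the radical of the polar form of some nontrivial combination of them. These combinations are parametrized by $\mathbb P^{m-1}$. So one of them, $q$, has a radical of dimension at least $(N-m+1)-(m-1)$. By (a), $q$ is a polynomial in $2m-1$ linear forms modulo $(U)$.

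It follows that $q$ is a polynomial in at most $2u+2m-1$ linear forms, among them a basis of $U$. Apply the inductive hypothesis to these linear forms and $m-1$ complementary quadrics. The resulting sequence has length at most $2^{m-1}(2u+4m-3)\le2^m(u+2m)$.
\end{proof}

\begin{prop}\label{upper}
If $I$ has height $h$ and is generated by at most $n$ quadrics, then
\[
\pd(S/I)\le2^hh(3n+5).
\]
\end{prop}

\begin{proof}
Let $W$ be the span of the generators, and choose $U$ as in Lemma~\ref{decomp}. Each element of a basis of $W\cap(U)$ can be written using $U$ and at most $3h$ further linear forms. So $W\cap(U)$ lies in the algebra generated by at most $3h(n+1)$ linear forms, and at most $h$ more quadrics are needed to span $W$. Now apply Lemma~\ref{doubling} and Proposition~\ref{subalg}.
\end{proof}

\section{Lower Bounds Based on Modules with Three Generators}\label{SecLower}

Here $\kk$ is any infinite field. We pass from an arbitrary ideal to a linear module, then to a linear module with four generators, then to one with three. After that we repeatedly halve the number of relations. At each step the old module is a direct summand of a weight piece of the new one.

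The \emph{size} of a list of polynomials is the sum of the degrees of all the terms that appear in it. The first step is the usual device of linearizing equations with auxiliary unknowns.

\begin{lem}\label{linearize}
Let $J\subseteq\kk[T]$ be generated by a list of forms of size $\sigma\ge1$, with degrees between $1$ and $d$. There is a linear module $L$ over $\kk[T,u]$ such that $\kk[T]/J$ is a $\kk[T]$-direct summand of $L$ and
\[
\reg(\kk[T]/J)\le\reg L+d-1.
\]
Its presentation matrix has at most $\sigma$ rows, $\sigma$ columns and $2\sigma$ nonzero entries.
\end{lem}

\begin{proof}
Start with one generator $e$. For each term $\mu=c_\mu t_{\mu,1}\cdots t_{\mu,\delta}$ of each form in the list, put $e_{\mu,0}=e$ and introduce generators $e_{\mu,1},\dots,e_{\mu,\delta-1}$ with the relations
\[
u\,e_{\mu,i}=t_{\mu,i}\,e_{\mu,i-1}\qquad(1\le i<\delta).
\]
For each form $f$ in the list, of degree $\delta$, impose the relation $\sum_\mu c_\mu t_{\mu,\delta}\,e_{\mu,\delta-1}=0$, where $\mu$ runs over the terms of $f$. This defines $L$, and the stated counts hold.

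Give $u$ weight $1$ and $e_{\mu,i}$ weight $d-1-i$. Then $L^{[d-1]}$ is generated by the elements $u^ie_{\mu,i}$. The relations of the first kind express these as $t_{\mu,1}\cdots t_{\mu,i}\,e$, and those of the second kind then become $fe=0$. So $L^{[d-1]}\cong\kk[T]/J$, and Lemma~\ref{weights} applies.
\end{proof}

In the next two constructions that use operators, an \emph{operator pair} is a finite-dimensional vector space $E$ with two endomorphisms $\alpha,\beta$, which need not commute. We write $\Hom_{\alpha,\beta}(E,F)$ for the space of linear maps that commute with both operators. For $p\in E^*$, we write $p\alpha$ and $p\beta$ for the composites.

\begin{lem}\label{four}
Let $L$ be a linear module over $\kk[T]$ whose presentation matrix has $b$ rows, $\rho$ columns and $\varepsilon$ nonzero entries. There is a linear module $M$ with four generators, over a polynomial ring with $b+2\rho+\varepsilon$ additional variables, such that $L(-1)$ is a $\kk[T]$-direct summand of $M$ and $\reg L\le\reg M+1$.
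\end{lem}

\begin{proof}
Let $(\varphi_{ik})$ be the matrix. Let $E$ have a basis consisting of a vector $g_i$ for each row and a vector $r_k$ for each column. Let $\alpha$ be diagonal in this basis with distinct eigenvalues, and define
\[
\beta g_i=\sum_{k\,:\,\varphi_{ik}\ne0}r_k,\qquad\beta r_k=0.
\]
For each $k$, the span of the $r_l$ with $l\ne k$ and the $g_i$ with $\varphi_{ik}=0$ is stable under $\alpha$ and $\beta$. Let $\pi_k\colon E\to F_k$ be the quotient by this span.

A map $E\to F_k$ that commutes with $\alpha$ sends each basis vector to a multiple of its image under $\pi_k$. If the map also commutes with $\beta$, then the multiplier of $g_i$ equals that of $r_k$ whenever $\varphi_{ik}\ne0$. So for $F=\bigoplus_kF_k$, the maps $\pi_k$ form a basis of $\Hom_{\alpha,\beta}(E,F)$. Note that $\dim E=b+\rho$ and $\dim F=\rho+\varepsilon$. Define $\lambda\colon F\to\kk[T]_1$ by $\lambda(\pi_kg_i)=\varphi_{ik}$ and $\lambda(\pi_kr_k)=0$.

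Adjoin bases of $F$ and $E^*$ to $T$ as new variables. Let $M$ have generators $e_0,e_1,e_2,e_3$ and relations
\begin{align*}
f\,e_0+(\alpha f)\,e_1+(\beta f)\,e_2+\lambda(f)\,e_3&=0\qquad(f\in F),\\
p\,e_0+(p\alpha)\,e_1+(p\beta)\,e_2&=0\qquad(p\in E^*).
\end{align*}
These are homogeneous if $F$ and $e_3$ have biweight $(1,0)$, $E^*$ has biweight $(0,1)$, and $T,e_0,e_1,e_2$ have biweight $(0,0)$.

We compute the part $M'$ of biweight $(1,1)$. Put $H=F\otimes E^*=\Hom_\kk(E,F)$. As a $\kk[T]$-module, $M'$ is generated by $He_0\oplus He_1\oplus He_2\oplus E^*e_3$. In these coordinates its relations are
\[
(\psi,\ \alpha\psi,\ \beta\psi,\ \lambda\psi)\qquad\text{and}\qquad(\psi,\ \psi\alpha,\ \psi\beta,\ 0)\qquad(\psi\in H),
\]
where $\lambda\psi$ is viewed in $\kk[T]_1\otimes E^*$. The second family eliminates the generators $He_0$, and the first family becomes
\[
(\alpha\psi-\psi\alpha,\ \beta\psi-\psi\beta,\ \lambda\psi)\qquad(\psi\in H).
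\]
The first two entries are constants, and they define a linear map on $H$ with kernel $\Hom_{\alpha,\beta}(E,F)$. The relations coming from a complement to this kernel only eliminate some of the generators in $He_1\oplus He_2$. The other generators there occur in no remaining relation. The remaining relations are
\[
(\lambda\pi_k)\,e_3=\sum_i\varphi_{ik}\,g_i^*e_3=0 .
\]
Hence $M'$ is the direct sum of $L(-1)$ and a free module. Since $M'$ is a direct summand of the part of total weight $2$, Lemma~\ref{weights} gives $\reg L+1\le\reg M+2$.
\end{proof}

\begin{lem}\label{three}
Let $M$ be a linear module with four generators over a polynomial ring $\kk[T]$ in $\nu$ variables. There is a linear module $M'$ with three generators and at most $20\nu$ relations, over a larger polynomial ring, such that $M_{\ge1}$ is a $\kk[T]$-direct summand of $M'$ and $\reg M\le\reg M'+3$.
\end{lem}

\begin{proof}
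Let $B=\kk[\alpha,\beta]/(\alpha,\beta)^4$, where now $\alpha$ and $\beta$ are commuting indeterminates of weight $1$. This algebra has dimension $10$, and its part $B^{[3]}$ of weight $3$ has dimension $4$. Identify $B^{[3]}$ with the span of the generators of $M$. The relations of $M$ then span a subspace $\Lambda\subseteq B^{[3]}\otimes\kk[T]_1$. It is killed by $\alpha$ and $\beta$, so
\[
V=(B\otimes\kk[T]_1)/\Lambda
\]
is a $B$-module graded by weight. We have $\dim V\le10\nu$ and $V^{[0]}=\kk[T]_1$. Thus $\Sym_\kk(V)$ is a polynomial ring containing $\kk[T]$, and it has a weight grading.

Let $M'$ be the module over $\Sym_\kk(V)$ with generators $e_0,e_1,e_2$, of weights $0,1,1$, and relations
\begin{equation}\label{tensorrel}
v\,e_1=(\alpha v)\,e_0,\qquad v\,e_2=(\beta v)\,e_0\qquad(v\in V).
\end{equation}
In each degree $s\ge1$, these relations eliminate the multiples of $e_1$ and $e_2$. What is left is $\Sym^s_\kk(V)e_0$ modulo the multiples of $(\alpha v)w-v(\alpha w)$ and $(\beta v)w-v(\beta w)$, for $v,w\in V$. That quotient is $\Sym_B^s(V)$. Since $\Sym_B(V)=B[T]/(\Lambda)$, we obtain
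\[
M'^{\,[3]}\cong\big((B^{[3]}\otimes\kk[T])/(\Lambda)\big)_{\ge1}=M_{\ge1}.
\]
By Lemma~\ref{weights}, $\reg M\le\max\{0,\reg M_{\ge1}\}\le\reg M'+3$.
\end{proof}

The fourth step is the source of the extra exponential. It works because a single quadric of large rank can impose many linear relations on a weight piece.

\begin{lem}\label{halve}
Let $M$ be a linear module over $\kk[T]$ with three generators and at most $16N$ relations, and let $\mfq\subseteq\kk[T]$ be generated by at most $m$ quadrics. Over a larger polynomial ring, there are a linear module $M'$ with three generators and $8N$ relations, and an ideal $\mfq'$ generated by at most $m+16$ quadrics, such that $(M/\mfq M)(-2)$ is a $\kk[T]$-direct summand of $M'/\mfq'M'$. Moreover,
\[
\reg(M/\mfq M)\le\reg(M'/\mfq'M').
\]
\end{lem}

\begin{proof}
Let $E$ be the operator pair with basis $g_1,\dots,g_N$ and
\[
\alpha g_i=g_{i+1},\qquad\beta g_i=g_{i-1},\qquad g_0=g_{N+1}=0.
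\]
An endomorphism that commutes with both operators preserves $\ker\beta=\kk g_1$, and so it is a scalar. Dually, evaluation identifies the quotient of $E^*\otimes E$ by all $p\alpha\otimes g-p\otimes\alpha g$ and $p\beta\otimes g-p\otimes\beta g$ with $\kk$.

Let $X$ be the span of the generators $\xi_0,\xi_1,\xi_2$ of $M$. Put $V'=E^*$ and $V''=X\otimes E$. The operators act on $V'$ by composition and on $V''$ through $E$. Adjoin bases of $V'$ and $V''$ to $T$ as new variables, of biweights $(1,0)$ and $(0,1)$. Let $M'$ have generators $e_0,e_1,e_2$ of biweight $(0,0)$, and relations \eqref{tensorrel} for $v$ in these two bases. There are $2(N+3N)=8N$ relations.

Eliminating $e_1$ and $e_2$ shows that the part of $M'$ of biweight $(1,0)$ is the free $\kk[T]$-module on $V'e_0$. By the first paragraph, the part of biweight $(1,1)$ is the free $\kk[T]$-module on $X$. Under this identification,
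\begin{equation}\label{pairing}
(\xi\otimes g)\cdot p\,e_0=p(g)\,\xi\qquad(\xi\in X,\ g\in E,\ p\in E^*).
\end{equation}

Allowing zero relations, list the relations of $M$ as $\sum_{a=0}^2\varphi_{a,i,k}\,\xi_a$, where $1\le i\le N$ and $1\le k\le16$. Define
\[
q_k=\sum_{a,i}\varphi_{a,i,k}\cdot(\xi_a\otimes g_i),\qquad\mfq'=(\mfq,q_1,\dots,q_{16}).
\]
Each $q_k$ is a quadric of biweight $(0,1)$. By \eqref{pairing}, $q_k\cdot g_i^*e_0=\sum_a\varphi_{a,i,k}\,\xi_a$. So the part of $M'/\mfq'M'$ of biweight $(1,1)$ is $(M/\mfq M)(-2)$. It is a direct summand of the part of total weight $2$, and Lemma~\ref{weights} gives the inequality.
\end{proof}

\begin{thm}\label{universal}
Let $J\subseteq\kk[T]$ be generated by a list of forms of size $\sigma\ge1$, with degrees between $1$ and $d$, in which every variable occurs. Let $j\ge0$, and let $\rho$ be a multiple of $8$ with $2^j\rho\ge140\sigma$. There are a polynomial ring $S\supseteq\kk[T]$ and an ideal $I\subseteq S$ with the following properties.
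\begin{enumerate}[(i)]
\item $I$ is generated by at most $\rho+16j$ quadrics and has height at most $3+16j$.
\item A shift of $\kk[T]/J$ is a $\kk[T]$-direct summand of $S/I$.
\item $\reg I\ge\reg J-d-3$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Lemmas~\ref{linearize} and~\ref{four}. This gives a linear module with four generators, over a ring with at most $(\sigma+1)+5\sigma\le7\sigma$ variables. Lemma~\ref{three} then gives a linear module with three generators and at most $140\sigma\le2^j\rho$ relations. Its regularity is at least $\reg(\kk[T]/J)-d-3$.

Starting from this module and $\mfq=0$, apply Lemma~\ref{halve} $j$ times. We obtain, over some polynomial ring $S'$, a linear module $M$ with three generators and at most $\rho$ relations, and an ideal $\mfq$ generated by at most $16j$ quadrics, such that
\[
\reg(M/\mfq M)\ge\reg(\kk[T]/J)-d-3 .
\]
The summand $L(-1)$ in Lemma~\ref{four} lies in positive degrees, so it survives the truncation in Lemma~\ref{three}. Hence a shift of $\kk[T]/J$ is a $\kk[T]$-direct summand of $M/\mfq M$.

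Let $S=S'[x_0,x_1,x_2]$. Let $I$ be generated by $\mfq$ and by one quadric $\ell_0x_0+\ell_1x_1+\ell_2x_2$ for each relation $\ell_0e_0+\ell_1e_1+\ell_2e_2$ of $M$. Then $I\subseteq(x_0,x_1,x_2)+\mfq S$, which proves (i). Give the $x_i$ weight $1$. Then $(S/I)^{[1]}\cong(M/\mfq M)(-1)$. This proves (ii), and (iii) follows from Lemma~\ref{weights}.
\end{proof}

One more lemma is needed when $n$ is close to $h$. It uses the form $\sum t_iy_i$ modulo the squares $t_i^2$, as in the examples of McCullough \cite{M1}.

\begin{lem}\label{aci}
Let $I=(q_1,\dots,q_m)\subseteq S$ be a nonzero ideal generated by quadrics, some of which may be zero. There is an ideal $I'$ of height $2m$, generated by $2m+1$ quadrics, with $\reg I'\ge\reg I$.
\end{lem}

\begin{proof}
In $S'=S[y_1,\dots,y_m,t_1,\dots,t_m]$, let
\[
I'=\Big(t_1^2,\dots,t_m^2,\ q_1+y_1^2,\dots,q_m+y_m^2,\ \sum_it_iy_i\Big).
\]
The first $2m$ generators form a regular sequence, and the last lies in their radical. So $I'$ has height $2m$. Give the $t_i$ weight $1$. The part of $S'/I'$ of weight $m$ is generated by $t_1\cdots t_m$, with annihilator $(q_i+y_i^2,\,y_i\mid1\le i\le m)$ in $S[y_1,\dots,y_m]$. It is therefore isomorphic to $(S/I)(-m)$, and Lemma~\ref{weights} applies.
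\end{proof}

\section{The Main Result}\label{SecMain}

The bounds of the last two sections now combine to answer Question~\ref{question}.

\begin{thm}\label{mainthm}
Let $\kk$ be an infinite field.
\begin{enumerate}[(i)]
\item $R(1,n)=2$ for $n\ge1$, and $R(2,n)=\max\{n,3\}$ for $n\ge2$.
\item There is an absolute constant $c>0$ such that, for all $3\le h<n$,
\[
c\,2^{h/33}(n-h)-1\;\le\;\log\log R(h,n)\;\le\;P(h,n)\;\le\;2^{h+3}h^2(n-h+1).
\]
\end{enumerate}
\end{thm}

\begin{proof}
For the upper bounds we may extend $\kk$ to its algebraic closure. An ideal of height $1$ generated by quadrics is either principal or the product of a linear form and an ideal generated by linear forms. In both cases its regularity is $2$. Together with Proposition~\ref{height2}, this proves (i).

The middle inequality in (ii) is \eqref{regpd}. The last one follows from Proposition~\ref{upper}, since $3n+5\le8n$ and $n\le h(n-h+1)$.

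For the first inequality, we claim that there is an absolute constant $c_0>0$ with the following property.
\begin{enumerate}
\item[($\ast$)] For each $j\ge0$ and each positive multiple $\rho$ of $8$, there is a nonzero ideal $I$ of height at most $3+16j$, generated by at most $\rho+16j$ quadrics, with $\log\log\reg I\ge c_02^j\rho-1$.
\end{enumerate}
The generators of the ideal $J_r$ of Theorem~\ref{MM} have size at most $2C^2r$. Take $r=\lfloor2^j\rho/(280C^2)\rfloor$. When $r\ge1$, Theorem~\ref{universal} gives an ideal $I$ with the required height and number of generators, and with $\reg I\ge2^{2^r}-C-3$. This proves ($\ast$) once $2^j\rho$ exceeds an absolute bound. Below that bound, we take $I=(x^2)$ and choose $c_0$ so small that $c_02^j\rho\le1$.

\medskip\noindent\textbf{Case 1: $n\ge3h+14$.} Apply ($\ast$) with $j=\lfloor(h-3)/16\rfloor$ and $\rho=8\lfloor(n-2h)/8\rfloor$. Then $2^j\ge2^{h/16-2}$ and $\rho\ge n-2h-7\ge(n-h)/2$. Add squares of new variables to $I$ until its height is exactly $h$. The number of generators is at most $\rho+(h-3)+h\le n$. Therefore
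\[
\log\log R(h,n)\ge c_0\,2^{h/16-3}(n-h)-1.
\]

\noindent\textbf{Case 2: $n<3h+14$ and $h\ge16$.} Put $m=\lfloor h/2\rfloor$, and apply ($\ast$) with $\rho=8$ and $j=\lfloor(m-8)/16\rfloor$. The resulting ideal is generated by at most $m$ quadrics, and $2^j\rho\ge2^{h/32}$. Apply Lemma~\ref{aci}, and add the square of a new variable if $h$ is odd. This gives an ideal of height $h$ generated by $h+1\le n$ quadrics, so
\begin{equation}\label{acibound}
\log\log R(h,n)\ge c_0\,2^{h/32}-1.
\end{equation}
Since $n-h\le2h+13$, the quantity $2^{h/32}$ is at least a fixed positive multiple of $2^{h/33}(n-h)$.

\medskip
Only finitely many pairs $(h,n)$ remain. For these, $\log\log R(h,n)\ge0$, and the inequality holds after decreasing $c$.
\end{proof}

\begin{cor}\label{triple}
Let $\Phi(n)$ be the largest regularity of an ideal generated by at most $n$ quadrics in a polynomial ring over an infinite field. Then
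\[
\frac{n}{16}-O(1)\;\le\;\log\log\log\Phi(n)\;\le\;n+O(\log n).
\]
The growth is still triply exponential if only almost complete intersections are allowed.
\end{cor}

\begin{proof}
For the lower bound, apply ($\ast$) with $\rho=8$ and $j=\lfloor(n-8)/16\rfloor$. The upper bound follows from \eqref{regpd} and Proposition~\ref{upper}, as $h\le n$. The last statement is \eqref{acibound} with $n=h+1$.
\end{proof}

Theorem~\ref{mainthm} implies that $P(h,n)>h(n-h+1)$ for all large $h$ and all $n>h$. It also implies that $\log\log R(3,n)$ grows linearly, so the doubly exponential bound on regularity that follows from \cite{GMM} has the correct order.

Theorem~\ref{universal} also bears on the method of \cite{GMM}, which relies on controlling the associated primes of quadratic ideals contained in a linear prime of height $2$. No comparably simple description is available for a linear prime of height $3$. Indeed, take $j=0$ in Theorem~\ref{universal}, so that $I\subseteq(x_0,x_1,x_2)$. By part (ii), every associated prime of the arbitrary ideal $J$ is the contraction of an associated prime of $I$.

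Two points are left open. We have not determined the constant in the exponent of $h$ in Theorem~\ref{mainthm}, which our bounds place between $1/33$ and $1$. Also, the lower bounds for $h\ge3$ are proved only over infinite fields, because Lemma~\ref{four} uses an operator with many distinct eigenvalues.

\end{document}
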